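\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assume}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
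\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cl}{\mathsf c}

\title[Hydrodynamics of the XY model]{Wave maps and harmonic map heat flow from the XY model at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a hydrodynamic limit for the direction of the magnetization in the XY model in dimension $d\ge3$, at all but countably many sufficiently low temperatures. The spins follow Hamilton's equations, perturbed by random exchanges of momenta and, optionally, by a weak thermostat. Depending on the friction, the limit is the wave map equation, its damped version, or the harmonic map heat flow into the circle. The proof rests on a hidden convexity of the model, which appears when one sums over the orientations of vortex clusters.
\end{abstract}

\maketitle

\section{Introduction}

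The subject of this paper is the large-scale motion of a lattice of coupled rotors in its ordered phase. Each site of $\T_N=(\Z/N\Z)^d$, $d\ge3$, carries an angle and a momentum, which obey
\begin{equation}\label{e:micro}
d\theta_x=p_x\,dt,\qquad
dp_x=\sum_{y\sim x}\sin(\theta_y-\theta_x)\,dt-\gamma_Np_x\,dt+\sqrt{2\gamma_N/\beta}\;dB_x .
\end{equation}
In addition, each pair of neighbours exchanges momenta at rate one. The friction $\gamma_N\ge0$ tends to zero and may vanish identically. In equilibrium, the spins $\sigma_x=e^{i\theta_x}$ form the XY model at inverse temperature $\beta$.

Without friction, energy and angular momentum are conserved. Their currents vanish in equilibrium, so the usual Euler equations predict no motion. According to the spin-wave hydrodynamics of Halperin and Hohenberg \cite{HH}, a broken continuous symmetry changes this picture. The direction of the magnetization becomes an additional slow variable, and it propagates as a wave whose speed is set by the spin stiffness.

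We prove this prediction out of equilibrium, with $\beta$ large but independent of $N$. On the time scale $N+\gamma_NN^2$, the magnetization converges to $m\,u(t,x)$. Here $m$ is the spontaneous magnetization, and the circle-valued map $u$ solves
\begin{equation}\label{e:macro}
a^2\big(\partial_t^2u+|\partial_tu|^2u\big)+(1-a)\,\partial_tu=\kappa\big(\Delta u+|\nabla u|^2u\big),
\qquad a=\lim_{N\to\infty}\frac1{1+\gamma_NN},
\end{equation}
with a stiffness $\kappa=\kappa(d,\beta)>0$; see Theorem~\ref{thm:main}. For $a=1$ this is the wave map equation, and for $a=0$ it is the harmonic map heat flow. The result holds for all macroscopic times. Apart from convergence of the initial profiles, it only requires relative entropy $O(N^{d-2})$, which is the cost of twisting the spins by a smooth function.

\subsection{Hydrodynamic limits with a broken symmetry}

Euler equations have been derived for Hamiltonian systems with conservative noise in \cite{OVY,BEO}. The slow fields there are conserved densities, and it is enough to identify the local state to leading order. For rotors, the gradient of the angles is not conserved, since it can slip by $2\pi$; see \cite{Sp} for a discussion of the chain. Moreover, the current that drives \eqref{e:macro} has size $1/N$, so we must identify the first correction to local equilibrium. Corrections of this size also appear in the incompressible limit of \cite{EMY}, where the equilibrium is a product measure.

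For real-valued fields with a uniformly convex gradient interaction, the diffusive limit is due to Funaki and Spohn \cite{FS}. For spins, the closest result we know is that of Gao, Kirkpatrick, Marzuola, Mattingly and Newhall \cite{GKMMN}. They obtain the harmonic map heat flow from Metropolis and Langevin dynamics when $\beta$ grows like a power of $N$, and they name the lack of convexity as an obstacle at fixed temperature. We are not aware of an earlier derivation of any case of \eqref{e:macro} from a short-range XY model at fixed temperature.

\subsection{Convexity for non-convex models}

The ordered phase has been studied through infrared bounds \cite{FSS}, duality \cite{FrSp,DW} and the renormalization group \cite{Ba}. We need estimates that survive a change of measure of entropy $N^{d-2}$, and we obtain them from convexity. Several authors have recovered convexity by introducing auxiliary variables \cite{BiSp,BrSp,BB} or by integrating out some of the sites \cite{CD}. We use both devices, together with a hierarchical decomposition of sparse sets of the kind introduced in \cite{FrSp2,Ga}.

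The new step is to condition on the vortex clusters while forgetting their orientations. The conditional measure is still symmetric. We show that it becomes uniformly log-concave once a block around each cluster is integrated out. This leads to a constitutive law, Theorem~\ref{thm:const}: in every approximately Gibbsian state of entropy $O(N^{d-2})$, the mean current is $\kappa$ times the gradient of the macroscopic phase.

\subsection{Other dynamics}

We do not treat fixed positive friction or the overdamped dynamics of \cite{GKMMN}. In those cases phase slips should renormalize the mobility, and the constitutive law alone does not close the equation. The exchange noise is needed in our proof, as is the fact that the spins lie on a circle. Countably many temperatures are excluded because we rely on the classification of Gibbs states in \cite{FP}.

\subsection{Outline}

Section~\ref{S:convex} describes the convex structure of the model, and Section~\ref{S:const} deduces the constitutive law. The dynamics is treated in Section~\ref{S:limit}. The main convexity estimate is proved in Section~\ref{S:blocks}. Appendices~\ref{S:peierls} and~\ref{S:coupling} contain a Peierls bound and a coupling lemma.

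\section{Convex structure of the XY model at low temperature}\label{S:convex}

After fixing the setting, we isolate the non-convexity of the model in a sparse set of defects. We then group the defects into clusters and integrate out a block around each of them. The outcome, in Section~\ref{S:transport}, is a coupling of any state of low entropy with a symmetric log-concave field.

\subsection{Setting}

Let $\mu_N$ be the probability measure on $(\R/2\pi\Z)^{\T_N}$ with density proportional to $e^{-\beta H}$, where $H(\theta)=-\sum_e\cos\nabla\theta(e)$.

\begin{notation}
The edge from $x$ to $x+e_i$ is written $(x,i)$, and $\nabla\psi(x,i)=\psi_{x+e_i}-\psi_x$. A \emph{form} is a real function on edges, its curl is its circulation around plaquettes, and $|\cdot|_A$ is the Euclidean norm on $A$. Edges and plaquettes are \emph{based} at their lowest corner. Distances are in the maximum norm, $Q_r(x)$ is the cube of radius $r$ around $x$, and $Q_r=Q_r(0)$. Shifts are denoted by $\tau_x$.

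For $g$ on $\T^d=(\R/\Z)^d$, we let $g_x$ be its mean over the cell $x/N+[0,1/N)^d$. The function equal to $\sigma_x$ on this cell is called $S_N$, and $\sigma^\ell_x$ is the mean of $\sigma$ over $Q_\ell(x)$. A function of $\theta$ is \emph{invariant} if global rotations preserve it. \emph{Even} and \emph{odd} refer to $\theta\mapsto-\theta$. Constants never depend on $N$, which is always large.
\end{notation}

\begin{assume}\label{ass}
We have $d\ge3$ and $\beta\ge\beta_0(d)$ for a sufficiently large $\beta_0(d)$, and the pressure of the XY model on $\Z^d$ is differentiable at $\beta$.
\end{assume}

This assumption is in force throughout. The pressure is convex, so its last part excludes at most countably many $\beta$. Let $\mu^\alpha$ be the Gibbs state on $\Z^d$ with boundary condition $\theta\equiv\alpha$. By \cite{FP}, these states are ergodic, and under Assumption~\ref{ass} every translation-invariant Gibbs state is a mixture of them. We have $\mu^\alpha(\sigma_0)=me^{i\alpha}$, with $m>0$ by \cite{FSS}.

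We write $\cH$ for relative entropy. The entropy inequality $\nu(X)\le\cH(\nu|\pi)+\log\pi(e^X)$ has the following consequence for $Y\ge0$:
\begin{equation}\label{e:ent}
\pi\big(e^{\lambda X-\lambda^2Y}\big)\le1\ \ \forall\lambda\in\R
\quad\Longrightarrow\quad
\nu(|X|)\le2\sqrt{(\cH(\nu|\pi)+1)\,\nu(Y)} .
\end{equation}

\begin{definition}
A sequence $(\nu_N)$ is \emph{admissible} if $\cH(\nu_N|\mu_N)=O(N^{d-2})$.
\end{definition}

\begin{lemma}[Local equilibrium]\label{lem:loceq}
Let $(\nu_N)$ be admissible and $g>0$ continuous. Draw $\theta$ from $\nu_N$ and, independently, $x$ with probability proportional to $g_x$. Then every limit point of the law of $\tau_x\theta$ is a mixture of the $\mu^\alpha$.
\end{lemma}

\begin{proof}
For $g=1$, a limit point is translation invariant and minimizes the specific free energy, because $\cH=o(N^d)$. It is a Gibbs state by the variational principle \cite[Ch.~15]{Ge}. For general $g$, a limit point is translation invariant and bounded by a multiple of such a state. Its ergodic components are therefore among the $\mu^\alpha$.
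\end{proof}

\subsection{Defects}

For $t,s\in\R$ and $k\in\Z$, set
\[
\rho(t)=\frac{e^{-\sqrt\beta t^2}}{\sum_{n\in\Z}e^{-\sqrt\beta(t+2\pi n)^2}},\qquad
w(k)=e^{-k^2/8-\sqrt\beta|k|/2},\qquad
\Gamma(s)=\log\sum_{k\in\Z}w(k)e^{ks}.
\]
Given $\theta$, and independently for each edge, choose a lift $\eta_e\in\nabla\theta(e)+2\pi\Z$ with probability $\rho(\eta_e)$. Then choose $k_e\in\Z$ with probability proportional to $w(k_e)e^{\sqrt\beta k_e\eta_e}$. We extend every law of $\theta$ in this way, which does not change relative entropies. Under $\mu_N$, the pair $(\eta,k)$ has weight
\begin{equation}\label{e:weight}
\prod_ew(k_e)\,e^{-V(\eta_e)+\sqrt\beta k_e\eta_e},\qquad V(t)=-\beta\cos t-\log\rho(t)+\Gamma(\sqrt\beta t).
\end{equation}
The reference measure is Lebesgue measure on each coset of the space of gradients that contains a $2\pi\Z$-valued form. On $\Z^d$, the law of $(\eta,k)$ under $\mu^\alpha$ is ergodic and independent of $\alpha$. We call it $\mu$.

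\begin{lemma}\label{lem:V}
The function $V$ is even, and $\beta/2\le V''\le C_0\beta$ for an absolute constant $C_0$.
\end{lemma}

\begin{proof}
We have $V''(t)/\beta=\cos t+4\Var(2\pi n)+\Var(k)$, where $n$ has weights $e^{-\sqrt\beta(t+2\pi n)^2}$ and $k$ has weights $w(k)e^{\sqrt\beta kt}$. In both cases the second differences of the log-weights are at most $-1/4$, so both variances are bounded. For $|t|\le1$ we have $\cos t\ge1/2$. For $t\ge1$, the weights of $k\ge0$ are proportional to $e^{-(k-k_0)^2/8}$ with $k_0\ge2\sqrt\beta$, and those of $k<0$ are smaller. Hence $\Var(k)\ge2$ for large $\beta$.
\end{proof}

Let $q=\curl\eta/2\pi$, which is integer valued. The \emph{mass} of a site $x$ is
\[
M_x=\Big\lceil\beta^{-1}\sum k_e^2+\sum q_\square^2\Big\rceil,
\]
where the sums run over the edges and plaquettes based at $x$. We write $M(A)=\sum_{x\in A}M_x$. A site with $M_x\ge1$ is a \emph{defect}.

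\subsection{Clusters and blocks}

Let $L_0=\beta$ and $L_{j+1}=(2^j\beta)^AL_j$, where $A=A(d)\ge1$ is fixed in Section~\ref{S:blocks}. On $\T_N$ we use the levels $j<J:=\lceil2\log_2\log N\rceil$, so that $L_J=N^{o(1)}$. On $\Z^d$ we use all levels.

\begin{definition}[Clusters]
Let $D_0$ be the set of defects. A \emph{cluster of level $j$} is a nonempty set $\cl\subset D_j$ with
\[
\operatorname{diam}\cl\le L_j,\qquad M(\cl)<2^{j+1},\qquad\operatorname{dist}(\cl,D_j\setminus\cl)>L_{j+1}/10 .
\]
Removing these clusters from $D_j$ gives $D_{j+1}$. The defects in $D_J$ are called \emph{frozen}.
\end{definition}

\begin{proposition}\label{prop:sparse}
For every law $\nu$ and $j\le J$, we have $\nu(M(D_j))\le\cH(\nu|\mu_N)+N^de^{-2^j}$.
\end{proposition}

The proof is in Appendix~\ref{S:peierls}. For an admissible sequence and any $r>0$, it follows that
\begin{equation}\label{e:rare}
\E M(D_J)=O(N^{d-2}),\qquad
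\lim_{K\to\infty}\limsup_{N\to\infty}\sum_{K\le j<J}L_{j+1}^r\big(N^{-d}\,\E|D_j|\big)^{1/2}=0 .
\end{equation}
The event $\{0\in D_j\}$ is local, so we also get $\mu(0\in D_j)\le e^{-2^j}$.

In each cluster choose a site $x_\cl$ in a translation-covariant way. The \emph{block} $B_\cl$ of a cluster of level $j$ is the union of the cube $Q_{L_{j+1}/100}(x_\cl)$ and of all blocks of lower level within distance $1$ of that cube. Let $E(B)$ be the set of edges with an endpoint in $B$. The following facts are immediate by induction on $j$.
\begin{enumerate}[(B1)]
\item $B_\cl\subset Q_{L_{j+1}/50}(x_\cl)$.
\item Any two blocks are nested or at distance at least $2$. In the second case their edge sets are disjoint.
\item The cube $Q_{L_{j+1}/20}(x_\cl)$ contains no edge or plaquette based in $D_j\setminus\cl$.
\end{enumerate}
An edge is \emph{free} if it lies in no $E(B)$.

Let $k_\cl$ and $q_\cl$ be the parts of $k$ and $q$ based in $\cl$. Since $\cl$ is isolated, $q_\cl$ is a closed $2$-form. As $d\ge3$, the Poincar\'e lemma with compact supports \cite{FrSp} gives a $2\pi\Z$-valued form $n_\cl$ supported in $Q_{2L_j}(x_\cl)$ with $\curl n_\cl=2\pi q_\cl$. We choose it covariantly and odd in $q_\cl$. To \emph{flip} $\cl$ is to replace $(\eta,k)$ by $(\eta-2n_\cl,k-2k_\cl)$. Flips preserve masses, clusters and blocks.

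\subsection{Effective energy}

Let $\Xi$ be the class of $(\eta,k)$ modulo flips and modulo the addition of gradients to $\eta$. Given $\Xi$, fix a reference orientation of each cluster and write
\begin{equation}\label{e:decomp}
\eta=\xi+\nabla\psi+\sum_\cl s_\cl n_\cl,\qquad k=k_*+\sum_\cl s_\cl k_\cl,\qquad s_\cl=\pm1 .
\end{equation}
Here $k_*$ is based in $D_J$, the function $\psi$ is supported in the blocks, and $\xi$ is divergence free at every site of every block. The form $\xi$ ranges over $h+\cY$, where
\[
\cY=\{\nabla\Phi:\ \Phi\text{ is harmonic at every site of every block}\}
\]
and $h$ is a form that is orthogonal to all gradients and determined by $\Xi$. The curl of $h$ is based in $D_J$. By (B3), $h$ is a gradient on each $E(B)$, and $k_*$ is supported on free edges.

For a block $B$ and a form $\xi$ that is a gradient on $E(B)$, define $W_B$ by
\begin{equation}\label{e:WB}
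e^{-W_B(\xi)}=\sum_s\int_{\R^B}\exp\Big(-\sum_{e\in E(B)}\big[V(\eta_e)-\sqrt\beta\,k_e\eta_e\big]\Big)\,d\psi .
\end{equation}
In this formula $\eta$ and $k$ are given by \eqref{e:decomp}, using only the clusters with $B_\cl\subset B$. We call $(s,\psi)$ the \emph{content} of $B$. The function $W_B$ is even, and it is unchanged when $\nabla\psi$ with $\psi\in\R^B$ is added to $\xi$. Set $\|\zeta\|_B=\min_{\psi\in\R^B}|\zeta+\nabla\psi|_{E(B)}$.

\begin{proposition}[Convexity of the block energies]\label{prop:convex}
For every block $B$ and all gradients $\xi,\zeta$ on $E(B)$,
\[
\tfrac14\beta\,\|\zeta\|_B^2\le D^2W_B(\xi)[\zeta,\zeta]\le C_0\beta\,\|\zeta\|_B^2 .
\]
\end{proposition}

The proof is postponed to Section~\ref{S:blocks}. Define
\[
\cE(\xi)=\sum_{e\text{ free}}V(\xi_e)+\sum_{B\text{ maximal}}W_B(\xi).
\]
This function is even, and on $\R h+\cY$ its Hessian lies between $\beta/4$ and $C_0\beta$. By \eqref{e:weight}, the law of $\xi$ under $\mu_N(\,\cdot\,|\Xi)$ is proportional to $\exp(-\cE(\xi)+\sqrt\beta\langle k_*,\xi\rangle)$. Given $\Xi$ and $\xi$, the contents of the maximal blocks are independent, with the weights in \eqref{e:WB}.

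\subsection{A transport inequality}\label{S:transport}

Let $\Xi^\circ$ be obtained from $\Xi$ by setting $h$ and $k_*$ to zero. It has the same clusters as $\Xi$, because a cluster of level $j$ is at distance more than $L_{j+1}/10$ from $D_J$.

\begin{proposition}\label{prop:transport}
A sample of any law $\nu$ can be coupled with a form $\xi^\circ\in\cY$, whose conditional law given $\Xi$ is proportional to $e^{-\cE}$, so that $\zeta_N:=\xi-\xi^\circ$ satisfies
\[
\E|\zeta_N|^2\le C\big(\cH(\nu|\mu_N)+1\big).
\]
\end{proposition}

\begin{proof}
Fix $\Xi$ and let $\mathcal Z(t,s)=\int_{th+\cY}\exp(-\cE(\xi)+s\sqrt\beta\langle k_*,\xi\rangle)\,d\xi$. For $s\in[0,1]$, let $\xi^s$ have the law normalized by $\mathcal Z(1,s)$. Lemma~\ref{lem:coupling} couples it with $\xi^\circ$ so that
\[
\E\big\langle\xi^s-\xi^\circ-h,\ D\cE(\xi^s)-D\cE(\xi^\circ)-s\sqrt\beta\,k_*\big\rangle=0 .
\]
The Hessian bounds then give
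\begin{equation}\label{e:sources}
\E|\xi^s-\xi^\circ|^2\le C(|h|^2+|k_*|^2).
\end{equation}

Next we bound $h$. By Pr\'ekopa's theorem \cite{BL}, the even function $t\mapsto-\log\mathcal Z(t,0)-\beta t^2|h|^2/8$ is convex. Hence $\mathcal Z(1,0)\le e^{-\beta|h|^2/8}\mathcal Z(0,0)$. Since $\E\xi^\circ=0$, \eqref{e:sources} yields $\partial_s\log\mathcal Z(1,s)\le C|k_*|(|h|+|k_*|)$. Using $|k_*|^2\le\beta M(D_J)$ and $w\le w(0)$, we obtain, with $c=\beta/32$,
\[
\mu_N(\Xi)\le e^{-2c|h|^2+CM(D_J)}\,\mu_N(\Xi^\circ).
\]
We sum this over the frozen data. Given the masses on $D_J$, there are at most $C^{M(D_J)}$ choices of $k_*$ and $\curl h$. Given $\curl h$, the constant part of $h$ ranges over a translate of $(2\pi/N)\Z^d$, so the corresponding sum of $e^{-c|h|^2}$ is bounded. The masses are summed by Lemma~\ref{lem:count}. Thus $\mu_N(e^{c|h|^2-C'M(D_J)})\le C$ for $C'$ large. The entropy inequality and Proposition~\ref{prop:sparse} now give
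\[
\nu(|h|^2+|k_*|^2)\le C\big(\cH(\nu|\mu_N)+1\big).
\]

Finally, a measure whose potential has Hessian at least $\beta/4$ satisfies Talagrand's inequality $W_2^2\le(8/\beta)\cH$ \cite{OV}. Applying it conditionally on $\Xi$ couples $\xi$ with $\xi^1$ so that $\E|\xi-\xi^1|^2\le C\cH(\nu|\mu_N)$. We glue this coupling to the one in \eqref{e:sources}.
\end{proof}

\section{The constitutive law}\label{S:const}

Throughout this section $(\nu_N)$ is admissible, and $\zeta_N$ is the form in Proposition~\ref{prop:transport}. We first show that $N\zeta_N$ converges weakly to the gradient of the macroscopic phase. Then we express the first correction to local equilibrium through $\zeta_N$. A Liouville property shows that only the mean of $\zeta_N$ matters.

\subsection{The macroscopic phase}

Since $|S_N|=1$, we may assume along a subsequence that $S_N$ converges in law in $H^{-1}(\T^d)$. We call the limit $m\,u$ and put $Z(u)=\im(\bar u\nabla u)$.

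\begin{proposition}\label{prop:phase}
Almost surely $u\in H^1(\T^d)$ and $|u|=1$. Moreover,
\[
\E\|\nabla u\|_{L^2}^2\le C\limsup_{N\to\infty}N^{2-d}\cH(\nu_N|\mu_N),
\]
and $N^{1-d}\sum_xg_x\,\E\zeta_N(x,i)\to\E\int gZ_i(u)$ for every smooth $g$.
\end{proposition}

\begin{proof}
Write $\xi^\circ=\nabla\Phi$ with $\sum_x\Phi_x=0$. With $\psi$ as in \eqref{e:decomp}, set $\hat\sigma=e^{i(\theta-\psi)}$ and $z=\hat\sigma e^{-i\Phi}$. The forms $n_\cl$ are $2\pi\Z$-valued, so
\begin{equation}\label{e:z}
z_{x+e_i}=z_x\,e^{i\zeta_N(x,i)} .
\end{equation}
Let $G_N$ be the zero-mean Green function of $\T_N$, which satisfies $|G_N(x)|\le C_d(1+|x|)^{2-d}$. The Brascamp--Lieb inequality \cite{BL} gives
\[
\Var(X(\Phi)\,|\,\Xi)\le\frac4\beta\,\E\Big[\sum_{x,y}G_N(x-y)\,\partial_xX\,\partial_yX\ \Big|\ \Xi\Big].
\]
In particular $\E[\Phi_x^2|\Xi]\le1$. By symmetry, the mean of $e^{i\Phi}$ over $Q_\ell(x)$ therefore has a real conditional expectation $b_x\ge1/2$. Its conditional variance is at most $C\ell^{2-d}$.

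Write $f\approx f'$ if $\lim_\ell\limsup_NN^{-d}\sum_x\E|f_x-f'_x|^2=0$. The above and \eqref{e:z} show that $\hat\sigma^\ell\approx bz$. Outside the blocks of level at least $K$, the variable $\hat\sigma_x$ is a local function, and it rotates with $\theta$. Put $\hat m=\mu^0(\hat\sigma_0)$. By \eqref{e:rare}, Lemma~\ref{lem:loceq} and the ergodic theorem,
\[
|\hat\sigma^\ell|\approx|\hat m|,\qquad\hat m\,\sigma^\ell\approx m\,\hat\sigma^\ell .
\]
Hence $b\approx|\hat m|\ge1/2$. After multiplying $z$ by a constant of modulus one, we get $\sigma^\ell\approx mz$.

Regard $z$ as a step function on $\T^d$. By \eqref{e:z}, its difference quotients have mean square norm at most $N^{2-d}\E|\zeta_N|^2$. So $z$ is tight in $L^2$. It converges in law to $u$, jointly with weak convergence of its difference quotients to $\nabla u$. This proves the first assertions. The last one follows from $\im(\bar z_x\nabla z(x,i))=\sin\zeta_N(x,i)$ and $|t-\sin t|\le t^2$.
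\end{proof}

\subsection{First correction to local equilibrium}

For a local function $G$ and smooth $g$, put
\[
I_N(G)=N^{1-d}\sum_xg_x\,\E\,\tau_xG .
\]
For a local function $F$ of $\theta$, put $\delta F=\partial_0F-\beta F\,\partial_0H$.

\begin{definition}
The sequence $(\nu_N)$ is \emph{asymptotically Gibbs} if $I_N(\delta F)\to0$ for every smooth $g$ and every even, invariant, local $F$ of class $C^1$.
\end{definition}

Let $\cC$ be the class of bounded odd functions of $(\eta,k)$ that depend on the edges of a cube and are $C^1$, with uniformly bounded gradient, on each set where $k$ and $\curl\eta$ are fixed. We write $D_\zeta G$ for the derivative in the direction of a gradient $\zeta$. We call $G\in\cC$ \emph{null} if $\E[G|\theta]$ is annihilated by the Gibbs kernel of some finite box.

\begin{lemma}\label{lem:null}
If $(\nu_N)$ is asymptotically Gibbs and $G$ is null, then $I_N(G)\to0$.
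\end{lemma}

\begin{proof}
Let $\Lambda$ be the box. For each value of the angles outside $\Lambda$, the equation
\[
\sum_{y\in\Lambda}(\partial_y-\beta\,\partial_yH)\,\partial_yf=\E[G|\theta]
\]
on the compact manifold $(\R/2\pi\Z)^\Lambda$ has a unique solution of conditional mean zero. This solution is local, odd and invariant, and $\partial_yf\in C^1$ for $y\in\Lambda$ by elliptic regularity. Thus $\E[G|\theta]$ is a finite sum of translates of functions $\delta F$. Translations are harmless: summation by parts and Lemma~\ref{lem:loceq} give $I_N(\tau_yG'-G')\to0$ for every continuous, odd, invariant, local $G'$.
\end{proof}

For $G\in\cC$, let $G^\flat=\mu_N(G\,|\,\Xi,\xi)$. This is the average of $G$ over the contents of the maximal blocks that have an edge in the cube of $G$. Let $E_G$ be the set of edges of the cube and of these blocks. The same formula defines $G^\flat$ on $\Z^d$, $\mu$-almost surely. If $\zeta$ is a gradient on $E_G$, then
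\begin{equation}\label{e:deriv}
D_\zeta G^\flat=(D_\zeta G)^\flat-\Cov\Big(G,\ \sum_B\big\langle\zeta,V'(\eta)-\sqrt\beta\,k\big\rangle_{E(B)}\ \Big|\ \Xi,\xi\Big).
\end{equation}
The terms in the sum are conditionally independent. The conditional variance of each equals the conditional mean of $\sum_{E(B)}V''(\eta_e)\zeta_e^2$ minus $D^2W_B[\zeta,\zeta]$, so it is at most $C_0\beta|\zeta|_{E(B)}^2$. Therefore
\begin{equation}\label{e:lip}
|D_\zeta G^\flat|\le C\,\|G\|_{C^1}\,|\zeta|_{E_G}.
\end{equation}
Define $G^K$ in the same way as $G^\flat$, using only the levels $j<K$ and treating $D_K$ as frozen. Then $G^K\in\cC$, and it also satisfies \eqref{e:deriv} and \eqref{e:lip}. The function $G-G^K$ is null, and $(G^K)^\flat=G^\flat$. Moreover $G^K=G^\flat$ unless a block of level at least $K$ has an edge in the cube of $G$.

\begin{proposition}\label{prop:repr}
Let $(\nu_N)$ be asymptotically Gibbs, and let $g>0$ be smooth with $\int g=1$. Along a subsequence, there is a stationary curl-free form $\zeta$ on $\Z^d$, with entries in $L^2(\mu)$, such that
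\[
\mu(\zeta(0,i))=\E\int gZ_i(u),\qquad I_N(G)\to\mu(D_\zeta G^\flat)\quad\text{for all }G\in\cC .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: replacing $G$ by $G^\flat$.} By Lemma~\ref{lem:null}, $I_N(G-G^K)\to0$. Let $X=\sum_xg_x\tau_x(G^K-G^\flat)$. Under $\mu_N(\,\cdot\,|\Xi,\xi)$, this is a centred function of the independent contents of the maximal blocks. Only those $x$ contribute whose cube meets a block of level at least $K$. The term at $x$ depends on a bounded number of blocks. Hence the oscillation of $X$ in the content of $B$ is bounded by numbers $c_B$, determined by $\Xi$, with
\[
\sum_Bc_B^2\le C\sum_{K\le j<J}L_{j+1}^{2d}\,|D_j| .
\]
The bounded differences inequality \cite{McD} gives $\mu_N(e^{\lambda X-\lambda^2\sum c_B^2})\le1$. By \eqref{e:ent} and \eqref{e:rare}, $N^{1-d}\E|X|$ vanishes as $N\to\infty$ and then $K\to\infty$. Thus $I_N(G-G^\flat)\to0$.

\emph{Step 2: using the coupling.} The function $\tau_xG^\flat(\Xi^\circ,\cdot)$ is odd, so $\tau_xG^\flat(\Xi^\circ,\xi^\circ)$ has mean zero and may be subtracted. The expected number of sites within distance $L_J$ of $D_J$ is at most $N^{d-2+o(1)}$, so these sites are negligible in $I_N$. Near every other site, $\zeta_N$ is a gradient and $k_*=0$. Summing over these other sites, we obtain
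\begin{equation}\label{e:mvt}
I_N(G)=N^{-d}\,\E\sum_xg_x\int_0^1D_{N\zeta_N}\tau_xG^\flat(\xi-t\zeta_N)\,dt+o(1).
\end{equation}

\emph{Step 3: passing to the limit.} Choose $x$ with probability $N^{-d}g_x$. By Proposition~\ref{prop:transport} and Lemma~\ref{lem:loceq}, $\tau_x(\eta,k,N\zeta_N)$ converges in law, along a subsequence, to a stationary triple $(\eta,k,\zeta)$. The pair $(\eta,k)$ has law $\mu$, and $\zeta$ is curl free and square integrable. Its mean is given by Proposition~\ref{prop:phase}.

By \eqref{e:lip}, the Cauchy--Schwarz inequality and \eqref{e:rare}, replacing $G^\flat$ by $G^K$ in \eqref{e:mvt} causes an error that vanishes as $N\to\infty$ and then $K\to\infty$. The same holds in the limit. For $G^K$, the integrand is local, continuous and bounded in $L^2$. Hence $I_N(G)\to\E D_\zeta G^\flat$. Finally, replace $\zeta$ by $\E[\zeta\,|\,\eta,k]$.
\end{proof}

\subsection{A Liouville property}

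\begin{proposition}\label{prop:liouville}
Let $\zeta$ be a stationary curl-free form in $L^2(\mu)$ with mean zero. If $\mu(D_\zeta G^\flat)=0$ for all null $G$, then $\mu(D_\zeta F^\flat)=0$ for all $F\in\cC$.
\end{proposition}

\begin{proof}
Write $\zeta=\nabla\phi$ with $\phi_0=0$. Let $\Pi_i$ be the projection onto the $\tau_{e_i}$-invariant functions. Applying it to $\curl\zeta=0$ shows that $\Pi_i\zeta(0,i)$ is invariant under all shifts, hence zero. The mean ergodic theorem gives
\begin{equation}\label{e:sublin}
\mu(\phi_x^2)=o(|x|^2).
\end{equation}

For $R$ large, let $K$ be the largest integer with $L_K\le\sqrt R$, and set $F_R=\sum_{x\in Q_R}\tau_xF$. We work with the blocks of level less than $K$. Call a maximal one \emph{active} if one of its edges has an endpoint in $Q_{2R}$. All active blocks and their edges lie in $Q^+=Q_{2R+\sqrt R}$. By \eqref{e:deriv} and the Efron--Stein inequality, for every gradient $\zeta'$,
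\[
|D_{\zeta'}F_R^K|\le C\cK\,|\zeta'|_{Q^+},\qquad\cK^2=R^d+\sum_{B\text{ active}}|B|^2 .
\]
We have $\mu(\cK^2)\le CR^d$, and $\cK\le CR^d$ surely.

Let $\Psi$ be the average of $F_R$, with the weights \eqref{e:weight}, over the contents of the active blocks and over the addition to $\eta$ of $\nabla\psi$ with $\psi\in\R^{Q_{2R}}$. It is an odd function of the configuration in $Q_{3R}$. Integrating the blocks first, $\Psi$ is the average $\langle F_R^K\rangle$ under a measure whose potential has Hessian at least $\beta/4$. Up to a linear term, this potential is the part $\cE_R$ of the effective energy that meets $Q_{2R}$. Thus
\[
D_{\zeta'}\Psi=\langle D_{\zeta'}F_R^K\rangle-\Cov\big(F_R^K,D_{\zeta'}\cE_R\big).
\]
The Brascamp--Lieb inequality bounds the two variances by $C\cK^2$ and $C|\zeta'|_{Q^+}^2$. Consequently
\begin{equation}\label{e:Psi}
|D_{\zeta'}\Psi|\le C\cK\,|\zeta'|_{Q^+}.
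\end{equation}
So $\Psi\in\cC$, and $F_R-\Psi$ is null by construction. By the hypothesis and stationarity,
\[
|Q_R|\,\mu(D_\zeta F^\flat)=\mu(D_\zeta\Psi^\flat).
\]

Consider the event that a block of level $j\ge K$ has an edge in $Q_{3R}$. By \eqref{e:lip}, it contributes at most $C\sum_{j\ge K}R^d(R+L_{j+1})^de^{-2^{j-1}}$ to the right-hand side. This tends to zero, since $R<L_{K+1}^2$.

Off this event, $\Psi^\flat=\Psi$. Fix $\varepsilon>0$. Let $\chi$ be supported in $Q_{2R}$ and equal to $1$ on $Q_{(2-\varepsilon)R}$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/\varepsilon R$. Adding $\nabla(\chi\phi)$ does not change $\Psi$, so $D_\zeta\Psi=D_{\zeta'}\Psi$ for $\zeta'=\nabla((1-\chi)\phi)$. By \eqref{e:sublin}, $\mu(|\zeta'|_{Q^+}^2)\le(C\varepsilon+o(1))R^d$. Now \eqref{e:Psi} and $R\to\infty$ give $|\mu(D_\zeta F^\flat)|\le C\sqrt\varepsilon$.
\end{proof}

\subsection{The spin stiffness}

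\begin{theorem}[Constitutive law]\label{thm:const}
There is a constant $\kappa=\kappa(d,\beta)\ne0$ with the following property. Let $(\nu_N)$ be admissible and asymptotically Gibbs, with $S_N\to mu$ in law. Then, for every smooth $g$,
\begin{equation}\label{e:const}
N^{1-d}\sum_xg_x\,\E\sin\nabla\theta(x,i)\ \longrightarrow\ \kappa\,\E\int gZ_i(u),
\end{equation}
and consequently
\begin{equation}\label{e:force}
N^{2-d}\sum_xg_x\,\E\,\partial_xH\ \longrightarrow\ \kappa\,\E\int\nabla g\cdot Z(u).
\end{equation}
\end{theorem}

We shall see in Theorem~\ref{thm:main} that $\kappa>0$.

\begin{proof}
By linearity, take $g>0$ with $\int g=1$. Consider all pairs
\[
\Big(\E\int gZ(u),\ \big(\lim I_N(\sin\eta_{(0,i)})\big)_{i\le d}\Big)\in\R^d\times\R^d
\]
that arise from some such $g$, sequence and subsequence. By Proposition~\ref{prop:repr} and Lemma~\ref{lem:null}, every linear combination of these pairs is represented by a form $\zeta$ that annihilates the null functions. By Proposition~\ref{prop:liouville}, their span is the graph of a linear map on a subspace of $\R^d$. This graph is invariant under the symmetries of the cube. Hence it is either trivial, in which case we put $\kappa=0$, or the graph of a scalar $\kappa$. This proves \eqref{e:const}.

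For \eqref{e:force}, write $\sum_xg_x\partial_xH=\sum_{x,i}(g_{x+e_i}-g_x)\sin\nabla\theta(x,i)$ and expand $g$ to second order. The second-order term vanishes by Lemma~\ref{lem:loceq}.

Suppose that $\kappa=0$. Let $f(x)=\exp(i\sin(2\pi nx_1))$ and $X=\re\int\bar fS_N$, and take $\nu_N\propto e^{N^{d-2}X}\mu_N$. Its entropy is at most $2N^{d-2}$. Integration by parts gives
\[
\E\,\tau_x\delta F=N^{-2}\,\E\big[\tau_xF\,\im(\bar f_x\sigma_x)\big],
\]
so the sequence is asymptotically Gibbs. Taking $F=1$ and using \eqref{e:force}, we find that $\E u=bf$ with $b$ real and $|b|\le1$. Proposition~\ref{prop:phase} gives
\[
n^2\int b^2\cos^2(2\pi nx_1)\le\|\nabla\E u\|_{L^2}^2\le C,
\]
uniformly in $n$. Hence $\int b\to0$ as $n\to\infty$.

On the other hand, under $\mu_N$ the same proposition shows that $u$ is a uniformly distributed constant. Since $|\int f|>1/2$, we get $\liminf\mu_N(X>m/2)>0$. Entropy is non-negative, so
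\[
m\int b=\lim\nu_N(X)\ge\liminf N^{2-d}\log\mu_N\big(e^{N^{d-2}X}\big)\ge m/2 ,
\]
a contradiction.
\end{proof}

\section{From the rotor lattice to wave maps and heat flow}\label{S:limit}

We now turn to the dynamics. We show that it is asymptotically Gibbs on time average, and that the magnetization turns with the mean angular velocity. The constitutive law then closes the balance of momentum.

Let $T_N=N+\gamma_NN^2$ and $a_N=N/T_N$. The accelerated process has generator $T_N(\cA+\cS+\gamma_N\cO)$, where
\[
\cA=\sum_x\big(p_x\partial_{\theta_x}-\partial_xH\,\partial_{p_x}\big),\qquad
\cS f=\sum_e(f^e-f),\qquad
\cO=\sum_x\big(\beta^{-1}\partial_{p_x}^2-p_x\partial_{p_x}\big).
\]
Here $f^e$ is $f$ evaluated after exchanging the momenta at the ends of $e$. The product $\pi_N$ of $\mu_N$ with centred Gaussians of variance $1/\beta$ is stationary.

\begin{assume}\label{ass:init}
We have $\gamma_N\to0$ and $a_N\to a$. The initial law has entropy $O(N^{d-2})$ relative to $\pi_N$. There are deterministic $u_0,v_0\in L^2(\T^d)$ such that, in probability and for all smooth $g$,
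\[
N^{-d}\sum_xg_x\sigma_x(0)\to m\int gu_0,\qquad N^{1-d}\sum_xg_xp_x(0)\to\int gv_0 .
\]
\end{assume}

\begin{remark}\label{rem:data}
By Proposition~\ref{prop:phase}, $u_0$ is necessarily a circle-valued map in $H^1$. Every smooth circle-valued $u_0$ and every smooth real $v_0$ can occur. To see this, condition $\pi_N$ on $|\arg\sum_x\sigma_x|\le1/N$. This costs entropy $O(\log N)$ and forces $u=1$. Then multiply $\sigma_x$ by $u_0(x/N)$ and add $v_0(x/N)/N$ to $p_x$. By the symmetry $(\theta,p)\mapsto-(\theta,p)$, the first-order change of the energy has mean zero, so the entropy is $O(N^{d-2})$.
\end{remark}

We fix a time horizon $t_*$, and all time integrals are over $[0,t_*]$. For $b=(b_x)$, put
\[
P_N(b)=T_NN^{-d}\sum_xb_xp_x,\qquad\|b\|^2=N^{-d}\sum_x|b_x|^2 .
\]
Thus $P_N$ is the field of angular velocities, and $\frac d{dt}\int gS_N=iP_N(g\sigma)$.

\subsection{Entropy estimates}

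\begin{lemma}\label{lem:est}
Under Assumption~\ref{ass:init}, the following hold.
\begin{enumerate}[(i)]
\item At all times $\E\sum_xp_x^2\le CN^d$. If $R(p)$ is local, centred under $\pi_N$ and of linear growth, and the $b_x(\theta)$ are bounded, then $\E|\sum_xb_x\tau_xR|\le C_RN^{d-1}(\E\|b\|^2)^{1/2}$.
\item If the functions $R_e(t,\theta,p)$ have linear growth and satisfy $R_e^e=-R_e$, then
\[
\E\Big|\int\sum_eR_e\,dt\Big|\le C\Big(\frac{N^{d-2}}{T_N}\,\E\int\sum_eR_e^2\,dt\Big)^{1/2}.
\]
\item For bounded fields $b^1,\dots,b^n$ depending on $(t,\theta)$, and for $\lambda>0$,
\[
\E\max_{r\le n}\Big(\Big|\int P_N(b^r)\,dt\Big|-\lambda\int\|b^r\|^2dt\Big)_+\le\frac C\lambda\big(1+N^{2-d}\log n\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The law of the path has entropy $O(N^{d-2})$ relative to the stationary process, and hence so do its marginals. The first bound in (i) is the entropy inequality. Under $\pi_N$, the variables $\tau_xR$ are sub-Gaussian, finitely dependent and independent of $\theta$. So the second bound follows from \eqref{e:ent}.

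For the rest we use the Feynman--Kac bound \cite[App.~1, Sec.~7]{KL}. It states that the stationary expectation of $\exp\int U_t\,dt$ is at most $1$ provided that
\[
\pi_N(U_tf^2)\le T_N\,\pi_N\big(f(-\cS-\gamma_N\cO)f\big)\qquad\text{for all }f\text{ and }t .
\]
In (ii), antisymmetry gives $|\pi_N(R_ef^2)|\le\pi_N(R_e^2f^2)^{1/2}\pi_N((f^e-f)^2)^{1/2}$. So $U=\lambda\sum R_e-\lambda^2T_N^{-1}\sum R_e^2$ is allowed, and \eqref{e:ent} concludes.

For (iii), we claim that for real $b$ and $\lambda$ the stationary expectation of
\[
\exp\Big(N^{d-2}\int\big[\lambda P_N(b)-C\lambda^2\|b\|^2\big]\,dt\Big)
\]
is at most $1$. If $\gamma_NN\le1$, then $T_N\le2N$, and we use Jensen's inequality in time and the Gaussian Laplace transform. If $\gamma_NN\ge1$, then $T_N\le2\gamma_NN^2$, and we use the Feynman--Kac bound with $\pi_N(b_xp_xf^2)=2\beta^{-1}\pi_N(b_xf\,\partial_{p_x}f)$. Now bound the exponential of the maximum by a sum and apply the entropy inequality.
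\end{proof}

The next lemma is a first-order version of the way in which noise on the momenta yields the Gibbs property in \cite{OVY,FFL}.

\begin{lemma}\label{lem:gibbs}
For $F$ even, invariant, local and $C^1$, and for smooth $\chi$ and $g$,
\[
\E\Big|\int\chi(t)\,N^{1-d}\sum_xg_x\,\tau_x\delta F\;dt\Big|\to0 .
\]
\end{lemma}

\begin{proof}
Call a local function \emph{negligible} if it has this property in place of $\delta F$. Let $f=F\sin p_0$. Apply Dynkin's formula to $\chi N^{1-d}\sum g_x\tau_xf$ and divide by $T_N$. The terms without the generator are $O(1/T_N)$ by (i), and the martingale has variance $O(N^{2-d}/T_N)$. So $(\cA+\cS+\gamma_N\cO)f$ is negligible. By (ii), so is $\cS f$. By (i) and $\gamma_N\to0$, so is $\gamma_N\cO f$.

With $c=\pi_N(\cos p_0)=\beta\,\pi_N(p_0\sin p_0)>0$, we have
\[
\cA f=\frac c\beta\,\delta F+\sum_y\Big(p_y\sin p_0-\frac c\beta\,\mathbf 1_{y=0}\Big)\partial_yF+(c-\cos p_0)\,F\,\partial_0H .
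\]
It remains to show that $R(p)G(\theta)$ is negligible when $R$ is as in (i) and $G$ is continuous, odd and invariant. Let $R^\ell$ be the mean of $\tau_yR$ over $y\in Q_\ell$. A translation of a finite set extends to a product of nearest-neighbour transpositions. So $R-R^\ell$ is a finite sum of terms $R'-(R')^e$, and $(R-R^\ell)G$ is negligible by (ii).

Finally, $\sum_xg_x\tau_x(R^\ell G)=\sum_yb_y\tau_yR$, where $b_y$ is the mean of $g_x\tau_xG$ over $x\in Q_\ell(y)$. Lemma~\ref{lem:loceq} for the time-averaged law and the ergodic theorem give $\lim_\ell\limsup_N\E\int\|b\|^2dt=0$. We conclude by (i).
\end{proof}

\subsection{The Josephson relation}

\begin{proposition}\label{prop:joseph}
For $r$ large, $(S_N,P_N)$ is tight in $L^2(0,t_*;H^{-1})\times H^r([0,t_*]\times\T^d)^*$. Every limit point $(mu,P)$ satisfies almost surely $P\in L^2$ and
\[
u=u_0e^{i\vartheta},\qquad Z(u)=Z(u_0)+\nabla\vartheta,\qquad\text{where }\vartheta(t)=\int_0^tP\,ds .
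\]
\end{proposition}

\begin{proof}
By (iii) with $n=1$, we have $\E|\int P_N(g)\,dt|\le C\|g\|_\infty$ and
\begin{equation}\label{e:equi}
\E\|S_N(t)-S_N(s)\|_{H^{-d-1}}\le C|t-s|^{1/2}.
\end{equation}
Together with $|S_N|=1$, this gives tightness. Applying (iii) to finite parts of a dense family of test functions gives $\E\sup_g(\langle P,g\rangle-\|g\|_{L^2}^2)\le C$, so $P\in L^2$. Proposition~\ref{prop:phase}, applied to time-averaged laws, shows that $|u|=1$ and
\begin{equation}\label{e:H1}
\E\|\nabla u(t)\|_{L^2}^2\le C\quad\text{for a.e. }t,
\end{equation}
with $C$ independent of $t_*$.

Let $g(t,x)$ be smooth and vanish at $t_*$. Then
\[
\mathcal R_N:=-\iint S_N\,\partial_tg-\int S_N(0)\,g(0)=i\int P_N(g\sigma)\,dt .
\]
Replace $g\sigma$ by its block average $(g\sigma)^\ell$. The difference is a sum over edges of $T_NN^{-d}\nabla p(e)$ times bounded functions of $(t,\theta)$. By (ii), the error in $L^1$ is at most
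\[
C_\ell\sqrt{T_N}/N=C_\ell\,(N^{-1}+\gamma_N)^{1/2}\to0 .
\]
Next apply (iii) to $b^r=(g\sigma)^\ell-gv^r$, where $v^1,\dots,v^n$ are smooth and deterministic. As $N\to\infty$ and then $\ell\to\infty$, we have $|\sigma^\ell|\to m$ in mean square by Lemma~\ref{lem:loceq}. Expanding the square and using $|u|=1$, we see that $\int\|\sigma^\ell-v^r\|^2dt$ tends to $\|mu-v^r\|_{L^2}^2$. With $\mathcal R$ the limit of $\mathcal R_N$, we get
\[
\E\max_{r\le n}\Big(|\mathcal R-i\langle P,gv^r\rangle|-C\lambda\|mu-v^r\|_{L^2}^2\Big)_+\le C/\lambda .
\]
Let the $v^r$ exhaust a dense subset of $L^2$, and then let $\lambda\to\infty$. This yields $\mathcal R=i\langle P,gmu\rangle$. In other words $\partial_tu=iPu$ and $u(0)=u_0$, so $u=u_0e^{i\vartheta}$.

Extend $u$ by $u_0$ to negative times. It is then a circle-valued map that is locally $H^1$ in space-time, and for such maps $\im(\bar u\,du)$ is closed. Hence $\partial_tZ(u)=\nabla P$, which is the last assertion.
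\end{proof}

\subsection{The hydrodynamic limit}

All ingredients of the main result are now in place.

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
Under Assumption~\ref{ass}, the constant $\kappa$ is positive. Let Assumption~\ref{ass:init} also hold, and let $\vartheta$ be the weak solution of
\begin{equation}\label{e:phase}
a^2\partial_t^2\vartheta+(1-a)\,\partial_t\vartheta=\kappa\Div\big(Z(u_0)+\nabla\vartheta\big),\qquad
\vartheta(0)=0,\quad a^2\partial_t\vartheta(0)=av_0 .
\end{equation}
Then, for every $t\ge0$ and every continuous $g$,
\[
N^{-d}\sum_xg_x\,\sigma_x(t)\ \longrightarrow\ m\int g\,u_0\,e^{i\vartheta(t)}\qquad\text{in probability}.
\]
Moreover, $P_N\to\partial_t\vartheta$ in probability as a space-time distribution.
\end{theorem}

\begin{proof}
Take a limit point as in Proposition~\ref{prop:joseph}, a smooth real $g$, and $0\le\chi\in C_c^\infty([0,t_*))$. The process $a_N^2P_N(g)=T_N^{-1}N^{2-d}\sum g_xp_x$ has drift
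\[
-N^{2-d}\sum_xg_x\,\partial_xH-(1-a_N)P_N(g)+N^{2-d}\sum_x\sum_{y\sim x}(g_y-g_x)\,p_x .
\]
The last term is $O(1/N)$ in $L^1$ by (i). The martingale part has variance at most $CN^{2-d}(1+\gamma_NN^2)/T_N$, which tends to zero. Therefore
\[
X_N:=\int\big[(1-a_N)\chi-a_N^2\chi'\big]P_N(g)\,dt-a_N\,\chi(0)\,N^{1-d}\sum_xg_xp_x(0)
\]
differs from $-\int\chi\,N^{2-d}\sum g_x\partial_xH\,dt$ by a term that vanishes in $L^1$. Jointly with $S_N$, it converges in law to
\[
X=\iint\big[(1-a)\chi-a^2\chi'\big]\,g\,\partial_t\vartheta-a\,\chi(0)\int gv_0 .
\]

Theorem~\ref{thm:const} concerns expectations, so we apply it after reweighting the paths. Let $Y\ge0$ be a bounded continuous function of the pair $(S,X)$ that vanishes for large $|X|$, with $\E Y(mu,X)>0$. Let $\nu_N$ be the law of $\theta(t)$ when the path is weighted by $Y(S_N,X_N)$ and the time by $\chi(t)$. It is bounded by a constant times the time-averaged law, so it is admissible. Since Lemma~\ref{lem:gibbs} gives convergence in $L^1$, it is asymptotically Gibbs. Now \eqref{e:force} yields
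\[
\E[YX]=-\kappa\,\E\Big[Y\iint\chi\,\nabla g\cdot Z(u)\Big].
\]
As $Y$ is arbitrary, $X=-\kappa\iint\chi\,\nabla g\cdot(Z(u_0)+\nabla\vartheta)$ almost surely. This is the weak form of \eqref{e:phase}. It is a linear ordinary differential equation for each Fourier mode, so it determines $\vartheta$ whatever the sign of $\kappa$. Thus the whole sequence converges in probability, and \eqref{e:equi} gives convergence at each fixed time.

Finally, suppose that $\kappa<0$. Take $\gamma_N=0$, $u_0=\exp(i\sin2\pi x_1)$ and $v_0=0$, which Remark~\ref{rem:data} allows. The phase of $u(t)$ is then $\cosh(2\pi|\kappa|^{1/2}t)\sin2\pi x_1$. For large $t_*$ this contradicts \eqref{e:H1}. Since $\kappa\ne0$, we conclude that $\kappa>0$.
\end{proof}

\begin{corollary}
For smooth data, the limit $u=u_0e^{i\vartheta}$ solves \eqref{e:macro}. In particular:
\begin{enumerate}[(a)]
\item If $\gamma_N=0$, then on the time scale $N$ the direction of the magnetization converges to a wave map with speed $\sqrt\kappa$.
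\item If $1/N\ll\gamma_N\ll1$, then on the time scale $\gamma_NN^2$ it converges to the solution of $\partial_tu=\kappa(\Delta u+|\nabla u|^2u)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Multiply \eqref{e:phase} by $iu$. In (b) we have $T_N/(\gamma_NN^2)\to1$, and \eqref{e:equi} allows the change of time scale.
\end{proof}

\section{Convexity of the block energies}\label{S:blocks}

This section proves Proposition~\ref{prop:convex}. Constants here depend only on $d$. We show by induction that blocks of level $j$ satisfy the proposition with $1/4$ replaced by $c_j=1/4+2^{-j-3}$. Single edges satisfy it with $c_{-1}=1/2$, by Lemma~\ref{lem:V}.

Let $\cl$ have level $j$ and centre $x_\cl=0$, and let $B=B_\cl$. Let $B_1,B_2,\dots$ be the maximal blocks strictly contained in $B$. We split $E(B)$ into \emph{pieces}: the sets $E(B_r)$ and the remaining single edges. Each piece has diameter at most $L_j$. Let $\cE_B$ be the sum of the energies $W_{B_r}$ or $V$ of the pieces. By (B3), $n_\cl$ is a gradient on each piece, and $k_\cl$ vanishes on each $E(B_r)$. Hence $e^{-W_B}=e^{-W_+}+e^{-W_-}$, where
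\begin{equation}\label{e:Wpm}
e^{-W_\pm(\xi)}=\int\exp\big(-\cE_B(\eta_\pm)\pm\sqrt\beta\,\langle k_\cl,\eta_\pm\rangle\big)\,d\psi_\pm,\qquad\eta_\pm=\xi\pm n_\cl+\nabla\psi_\pm,
\end{equation}
and $\psi_\pm$ ranges over the functions on $B\setminus\bigcup_rB_r$.

By the induction hypothesis, $\cE_B(\eta_\pm)-\frac12c_{j-1}\beta\|\xi\|_B^2$ is jointly convex in $(\xi,\psi_\pm)$. Pr\'ekopa's theorem gives $D^2W_\pm\ge c_{j-1}\beta\|\cdot\|_B^2$. Differentiating under the integral, in the direction of a minimal representative, gives $D^2W_\pm\le C_0\beta\|\cdot\|_B^2$. With $\varpi=e^{W_B-W_+}\in(0,1)$, we have
\begin{equation}\label{e:mix}
D^2W_B=\varpi D^2W_++(1-\varpi)D^2W_--\varpi(1-\varpi)\,(DW_+-DW_-)^{\otimes2}.
\end{equation}
The upper bound follows. For the lower bound, we must show that the orientation of $\cl$ is hardly felt at the boundary of $B$. We begin by replacing $n_\cl$ with a form of small norm.

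\begin{lemma}\label{lem:source}
There is $\psi_0$ supported in $Q_{4L_j}$ such that $n=n_\cl+\nabla\psi_0$ satisfies $|n|\le C2^j$.
\end{lemma}

\begin{proof}
On $\Z^d$, let $n'=2\pi\curl^*(-\Delta)^{-1}q_\cl$. The Green function is bounded, so $|n'|\le C\sum|q_\cl|\le C2^j$. Since $q_\cl$ is closed, $n'$ has the same curl as $n_\cl$. Thus $n'=n_\cl+\nabla\phi$, and $\nabla\phi=n'$ on the annulus $Q_{4L_j}\setminus Q_{2L_j}$. Normalize $\phi$ to have mean zero there. Take $\psi_0=\chi\phi$, where $\chi=1$ on $Q_{3L_j}$, $\chi=0$ outside $Q_{4L_j-1}$, and $|\nabla\chi|\le C/L_j$. The Poincar\'e inequality on the annulus gives $|n|\le C|n'|$.
\end{proof}

Replacing $n_\cl$ by $n$ in \eqref{e:Wpm} does not change $W_\pm$, and we do so. Couple $\psi_+$ and $\psi_-$ by Lemma~\ref{lem:coupling}, and let $y=\psi_+-\psi_-$. Extend $y$ by zero outside $B$. Extend it into each $B_r$ so that $\upsilon:=2n+\nabla y$ has minimal norm on $E(B_r)$. For $\alpha\in(0,1)$ put
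\[
\varrho(x)=L_j+|x|,\qquad\omega=\varrho^\alpha,\qquad|\upsilon|_\omega^2=\sum_{x,i}\omega(x)\,\upsilon(x,i)^2 .
\]

\begin{lemma}\label{lem:decay}
There is $\alpha=\alpha(d)>0$ such that $\E|\upsilon|_\omega^2\le C4^jL_j^\alpha$ for every $\xi$.
\end{lemma}

\begin{proof}
Let $\mathsf A=\sum_X\mathsf A_X$ be the mean of $D^2\cE_B$ along the segment from $\eta_-$ to $\eta_+$, decomposed over the pieces $X$. By induction and the choice of extension,
\[
\mathsf A_X(\upsilon,\upsilon)\ge\tfrac14\beta\,|\upsilon|_X^2,\qquad
|\mathsf A_X(\upsilon,\upsilon')|\le C_0\beta\,|\upsilon|_X|\upsilon'|_X
\]
for every gradient $\upsilon'$ on $X$. Lemma~\ref{lem:coupling}, with multiplication by $\omega$ as the matrix, gives
\[
\E\,\mathsf A\big(\upsilon,\nabla(\omega y)\big)=2\sqrt\beta\;\E\langle k_\cl,\nabla(\omega y)\rangle .
\]
Let $\omega_X$ be the value of $\omega$ at one site of $X$. On $X$ we have
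\[
\nabla(\omega y)=\omega_X\upsilon-2\omega_Xn+\nabla\big((\omega-\omega_X)y\big).
\]
The function $\varrho$ varies by a factor at most $2$ on $X$. So the last term is bounded by $C\alpha\,\omega(|\nabla y|+|y|/\varrho)$.

Hardy's inequality on $\Z^d$, $d\ge3$, reads $\sum_xf_x^2/(1+|x|)^2\le C|\nabla f|^2$ for finitely supported $f$. Applied to $\omega^{1/2}y$, it gives $\sum\omega y^2/\varrho^2\le C|\nabla y|_\omega^2$ for small $\alpha$. Altogether,
\[
\E|\upsilon|_\omega^2\le C\,\E\Big[\big(|n|_\omega+\alpha|\nabla y|_\omega\big)|\upsilon|_\omega+\beta^{-1/2}|k_\cl|_\omega\,|\nabla y|_\omega\Big].
\]
Now $|\nabla y|_\omega\le|\upsilon|_\omega+2|n|_\omega$. For $\alpha$ small we can absorb, and we get $\E|\upsilon|_\omega^2\le C(|n|_\omega^2+\beta^{-1}|k_\cl|_\omega^2)$. Lemma~\ref{lem:source} and $\beta^{-1}|k_\cl|^2\le M(\cl)$ finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
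Let $\zeta=\nabla\phi$ on $E(B)$. We may assume that $|\zeta|_{E(B)}=\|\zeta\|_B$. Put $R=L_{j+1}/100$, so that $Q_R\subset B$, and normalize $\phi$ to have mean zero on $Q_R$. Let $\chi=1$ on $Q_{R/2}$ and $\chi=0$ outside $Q_{R-1}$, with $|\nabla\chi|\le C/R$. Then $\zeta'=\zeta-\nabla(\chi\phi)$ vanishes on $Q_{R/2}$, and $|\zeta'|\le C\|\zeta\|_B$ by the Poincar\'e inequality.

Since $\chi\phi$ is supported in $B$, we have $DW_\pm[\zeta]=DW_\pm[\zeta']=\E\,D\cE_B(\eta_\pm)[\zeta']$. Lemma~\ref{lem:decay} gives
\[
\big|(DW_+-DW_-)[\zeta]\big|=\big|\E\,\mathsf A(\upsilon,\zeta')\big|\le C\beta\,2^j\,(L_j/L_{j+1})^{\alpha/2}\,\|\zeta\|_B .
\]
Choose $A=3/\alpha$, so that $(L_j/L_{j+1})^\alpha=8^{-j}\beta^{-3}$. The square of the right-hand side is then at most $C\beta^{-1}2^{-j}\|\zeta\|_B^2$. For $\beta\ge\beta_0(d)$ this is less than $(c_{j-1}-c_j)\beta\|\zeta\|_B^2$, and \eqref{e:mix} completes the induction.
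\end{proof}

\appendix

\section{Peierls estimate for the defects}\label{S:peierls}

Constants in this appendix depend only on $d$.

\begin{lemma}\label{lem:peierls}
For $D\subset\T_N$ and integers $n_x\ge1$,
\[
\mu_N(M_x\ge n_x\text{ for all }x\in D)\le\exp\Big(-\beta^{1/4}\sum_{x\in D}n_x\Big).
\]
\end{lemma}

\begin{proof}
Let $X_e=1+\eta_e^2+k_e^2/\beta$ if $k_e\ne0$ or $|\eta_e|>1/4$, and let $X_e=0$ otherwise. A plaquette with $q\ne0$ has an edge with $|\eta_e|\ge\pi|q|/2$. So $2M(D)\le C\sum_{e\in E}X_e$ for a deterministic set $E$ of at most $C|D|$ edges. Put $\lambda=C\beta^{1/4}$ with this constant.

Given $\eta_e$, the integer $k_e$ has Gaussian tails around a mode of size at most $4\sqrt\beta|\eta_e|+1$. Hence $\E[e^{\lambda X_e}|\eta_e]\le e^{C\lambda(1+\eta_e^2)}$. If $|\eta_e|\le1/4$, this expectation is at most $2$, because $k\ne0$ has probability at most $e^{-k^2/8-\sqrt\beta|k|/4}$. Let $t\in[-\pi,\pi]$ represent $\nabla\theta(e)$. Summing over the lifts with $\rho(\eta)\le e^{-\sqrt\beta(\eta^2-t^2)}$, we find that $\E[e^{\lambda X_e}|\theta]$ is at most $3$ if $|t|\le1/4$, and at most $e^{C\sqrt\beta}$ otherwise. In both cases it is at most $3e^{\beta(1-\cos t)/2}$.

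By Ginibre's inequality \cite{Gi}, the mean of $\cos\nabla\theta(e)$ is non-decreasing in every ferromagnetic coupling. It is therefore at least its value for an isolated edge. Integrating this bound as the couplings on $E$ decrease from $\beta$ to $\beta/2$ gives
\[
\mu_N\Big(e^{\frac\beta2\sum_E(1-\cos\nabla\theta)}\Big)\le\bigg(\frac{\int_{-\pi}^\pi e^{\beta(\cos t-1)/2}\,dt}{\int_{-\pi}^\pi e^{\beta(\cos t-1)}\,dt}\bigg)^{|E|}\le C^{|E|}.
\]
Thus $\mu_N(e^{2\beta^{1/4}M(D)})\le C^{|D|}$, and Markov's inequality concludes.
\end{proof}

Call a set $D$ with positive integer masses \emph{$j$-heavy} if $M(D\cap Q_{L_i/4}(x))\ge2^i$ for all $x\in D$ and all $i\le j$.

\begin{lemma}\label{lem:count}
The set $D_j$ is $j$-heavy. For some $C_1$, the sum of $\beta^{-C_1M(D)}$ over all $j$-heavy sets with masses in $\T_N$ is at most $\exp(N^de^{-2^j})$.
\end{lemma}

\begin{proof}
If $x\in D_j$ and $i\le j$, then $D_i\cap Q_{L_i/4}(x)\subset D_j$, since a cluster containing such a point would contain $x$. So it suffices to treat $i=j$, which we do by induction.

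Let $x\in D_{j+1}$. The set $A_x=D_j\cap Q_{L_j/2}(x)$ is not a cluster. Either its mass is at least $2^{j+1}$, or some $y\in D_j\setminus A_x$ lies within $L_{j+1}/10$ of it. In the second case, the disjoint cubes of radius $L_j/4$ around $x$ and $y$ carry mass at least $2^{j+1}$ of $D_j$. In both cases, the points found are joined to $x$ within $D_j$ by steps of length at most $L_{j+1}/10$. So they belong to $D_{j+1}$, and they lie in $Q_{L_{j+1}/4}(x)$.

Now let $D$ be $j$-heavy with total mass $n$. Let $\mathcal N_i$ be a maximal subset of $D$ with mutual distances greater than $L_i/2$. Then $|\mathcal N_i|\le n2^{-i}$, and every point of $D$ lies within $L_i/2$ of $\mathcal N_i$. Given $\mathcal N_j$, the number of choices of $\mathcal N_{j-1},\dots,\mathcal N_0$, of $D$ and of the masses is at most
\[
2^n\big(e(3L_0)^d\big)^n\prod_{i<j}\big(e(3L_{i+1})^d\big)^{n2^{-i}}\le\beta^{Cn},
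\]
because $\log L_i\le C(i+1)^2\log\beta$. If $|\mathcal N_j|=r$, then $n\ge r2^j$. For $C_1$ large, the sum is therefore at most $\sum_r\binom{N^d}re^{-r2^j}\le\exp(N^de^{-2^j})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
For large $\beta$ we have $e^{1-\beta^{1/4}}\le\beta^{-C_1}$. The two lemmas give $\log\mu_N(e^{M(D_j)})\le N^de^{-2^j}$, and the entropy inequality concludes.
\end{proof}

\section{Coupling of log-concave measures}\label{S:coupling}

The following is the synchronous coupling used in \cite{FS}.

\begin{lemma}\label{lem:coupling}
Let $U_\pm\in C^2(\R^n)$ have Hessians bounded above and below by positive constants. There is a coupling $(X_+,X_-)$ of the laws proportional to $e^{-U_\pm}$ such that, for every symmetric matrix $\Omega$,
\[
\E\big\langle\Omega(X_+-X_-),\ \nabla U_+(X_+)-\nabla U_-(X_-)\big\rangle=0 .
\]
\end{lemma}

\begin{proof}
Solve $dX_\pm=-\nabla U_\pm(X_\pm)\,dt+\sqrt2\,dB$ with the same Brownian motion, starting each component from its stationary law. The time averages of the joint law are tight, and any limit point is a stationary coupling. Under it, $\langle\Omega(X_+-X_-),X_+-X_-\rangle$ is differentiable in time and has constant expectation. Its derivative is $-2$ times the integrand in the statement.
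\end{proof}

\end{document}
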